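\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
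\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Spec}{Spec}

\title{Saturation for sheaves on rational and ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J60, 14D20, 14F22}
\keywords{Moduli of sheaves, Bogomolov inequality, saturation, Brauer groups}

\begin{document}

\begin{abstract}
We prove that on a polarized complex surface $(X,H)$ with $K_X\cdot H<0$, a class of positive rank is represented by a semistable sheaf as soon as one of its positive multiples is. We deduce that slope-stable sheaves satisfy a sharp Bogomolov inequality that does not involve the rank. Dr\'ezet and Le Potier established such an inequality on the plane, and Coskun and Huizenga on Hirzebruch surfaces. Our proof applies to all rational and ruled surfaces. It compares the Brauer class obstructing a universal sheaf with a division algebra over a local field.
\end{abstract}

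\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The numerical class of a torsion-free sheaf on a surface is recorded by its rank $r$, its total slope $\nu=c_1/r$ and its discriminant $\Delta=\nu^2/2-\ch_2/r$. A basic open problem is to decide which classes belong to semistable sheaves. Bogomolov's inequality $\Delta\ge0$ is necessary. Stable sheaves exist when $\Delta$ is large, but the general existence theorems give a threshold that depends on the rank. On $\PP^2$, Dr\'ezet and Le Potier \cite{DLP} solved the problem, and in their answer the rank plays no role beyond the integrality of the Chern classes.

Coskun and Huizenga \cite{CH} showed that on a polarized Hirzebruch surface there is likewise a function $\delta_H(\nu)$ with two properties. Slope-stable sheaves exist in every class with $\Delta>\delta_H(\nu)$, and those with $\Delta<\delta_H(\nu)$ are exceptional. Rudakov \cite{Ru} classified the semistable classes on the anticanonically polarized quadric. Levine and Zhang \cite{LZ} obtained an existence criterion on anticanonically polarized del Pezzo surfaces of degree at least $3$, and Yoshioka \cite{Yo} obtained one on certain irrational geometrically ruled surfaces. These results rest on explicit constructions of complete families of sheaves. A main tool is Walter's irreducible stack of prioritary sheaves \cite{Wa}, which contains all semistable sheaves when $(K_X+F)\cdot H<0$ for the fiber $F$ of a ruling.

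Here we settle the question of dependence on the rank whenever $K_X\cdot H<0$. Write $N(X)$ for the numerical Grothendieck group of $X$ and $\chi(-,-)$ for its Euler form.

\begin{theorem}\label{main}
Let $X$ be a smooth connected projective surface over $\C$, and let $H$ be an ample divisor with $K_X\cdot H<0$. Let $v\in N(X)$ have positive rank, and let $m\ge2$. In \textup{(1)} and \textup{(2)}, \textup{(}semi\textup{)}stability may be understood in the sense of Gieseker, in the twisted sense of Matsuki--Wentworth, or in the sense of slopes.
\begin{enumerate}
\item There is a semistable sheaf of class $mv$ if and only if there is one of class $v$.

This is Theorem~\ref{thm:semistable}.
\item There is a stable sheaf of class $mv$ if and only if there is one of class $v$ and $\chi(v,v)<0$.

This is Theorem~\ref{thm:stable}.
\item There is a function $\delta_H\colon\Num(X)_\Q\to\mathbb R$, depending only on $(X,H)$, with the following properties. If $\Delta(v)>\delta_H(\nu(v))$, then a slope-stable sheaf of class $v$ exists. If $\Delta(v)<\delta_H(\nu(v))$, then every slope-stable sheaf of class $v$ is exceptional.

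This is Corollary~\ref{cor:delta}.
\item If the Gieseker moduli space of class $v$ has a connected component consisting of stable sheaves, then $v$ is primitive and the moduli space is fine.

This follows from Theorem~\ref{thm:primitive} and Corollary~\ref{cor:fine}.
\end{enumerate}
\end{theorem}

\begin{remark}
Every rational or birationally ruled surface has polarizations with $K_X\cdot H<0$. If a positive multiple of $-K_X$ is linearly equivalent to a nonzero effective divisor, then all polarizations have this property. The condition is weaker than Walter's. For example, if $H=-K_X$ on a del Pezzo surface of degree $d\le2$, then $(K_X+F)\cdot H=2-d\ge0$ for every ruling.
\end{remark}

\begin{remark}
We do not compute $\delta_H$, so the full classification of semistable classes is not achieved here. We also make no claim when $K_X\cdot H\ge0$. The content of Theorem~\ref{main} is that an existence result proved in a conveniently large rank automatically holds in the smallest rank allowed by integrality.
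\end{remark}

The proof runs as follows. Suppose that the stability condition is generic and that $m$ is minimal such that $mv$ is the class of a semistable sheaf. The moduli space $M$ of class $mv$ is then smooth and projective, and all its points are stable. A Chern number on $M$ counts the members of $M$ receiving a nonzero map from a fixed member, so this number is $1$. It depends only on the numerical class of the fixed member, which we may therefore replace by $m$ copies of a virtual sheaf of class $v$.

We then twist these $m$ copies by a division algebra of degree $m$ over $k=\C(\!(s)\!)(\!(t)\!)$. The Chern number becomes the degree of a zero-cycle on a Severi--Brauer scheme over $M_k$. At each closed point of that scheme, the division algebra cancels the Brauer class $\alpha$ obstructing a universal sheaf. But $M$ is proper, so $\alpha$ vanishes at every point with values in a finite extension of $k$. Each closed point therefore splits the division algebra, and $m$ divides $1$.

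The Chern number is the one used to describe the diagonal of a moduli space by Ellingsrud--Str\o mme \cite{ES}, Beauville \cite{Be} and Markman \cite{Ma}. Its use to prove connectedness goes back to Mukai; see \cite[Section 4]{KLS}. Testing Brauer classes at integral points of local fields is a standard technique, applied to moduli stacks in \cite{AM} and \cite[Section 5]{ABJJL}. The new ingredient is the divisibility statement, Proposition~\ref{prop:divisible}.

The steps are carried out in this order:
\begin{itemize}
\item Prove the divisibility of Chern numbers of twisted bundles. See Section~\ref{sec:brauer}.
\item Deduce that a compact component of stable sheaves has primitive class. See Section~\ref{sec:compact}.
\item Prove saturation for a generic twist, and then for any twist by removing exceptional factors from a Harder--Narasimhan filtration. See Section~\ref{sec:semistable}.
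\item Pass from semistable to stable sheaves by deforming subsheaves. See Section~\ref{sec:stable} and the appendix.
\end{itemize}

\section{The Brauer group}\label{sec:brauer}

In this section, $M$ is a smooth connected projective complex variety of dimension $n$, and $\alpha\in\Br(M)$ is the class of an Azumaya algebra. We fix a $\mathbb G_m$-gerbe representing $\alpha$. An \emph{$\alpha$-twisted sheaf} is a sheaf of weight one on this gerbe, or equivalently a module over the Azumaya algebra; see \cite[Chapters 1 and 2]{Ca}. Twisted coherent sheaves on $M$ have finite resolutions by twisted vector bundles. We write $K_0(M,\alpha)$ for their Grothendieck group.

For a nonzero $\alpha$-twisted vector bundle $\cA$, let $\pi\colon\PP(\cA)\to M$ be the Severi--Brauer scheme of lines in $\cA$. It carries a twisted line bundle $\cO(-1)\subset\pi^*\cA$, so $\pi^*\alpha=0$. If $\cB$ is another $\alpha$-twisted vector bundle, then $\cB(1):=\mathcal Hom(\cO(-1),\pi^*\cB)$ is an ordinary vector bundle. These constructions make sense over any base field.

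\begin{definition}
Suppose that $\cA\ne0$ and $\rk\cB-\rk\cA=n-1$, so that $\rk\cB=\dim\PP(\cA)$. We set
\[e(\cA,\cB):=\deg c_{\mathrm{top}}(\cB(1))\in\Z.\]
\end{definition}

\begin{notation}\label{not:cover}
Choose a surjective, generically finite morphism $f\colon M'\to M$ from a smooth connected projective variety, together with a trivialization of the pulled back gerbe. For example, resolve the closure of a closed point of the generic fiber of some $\PP(\cA)\to M$. Then $f^*$ takes twisted sheaves to ordinary ones.
\end{notation}

\begin{lemma}\label{lem:e}
We have $\deg(f)\,e(\cA,\cB)=\deg c_n\big(f^*[\cB]-f^*[\cA]\big)$.
\end{lemma}

\begin{proof}
Base change along $f$ multiplies $e$ by $\deg(f)$, so we may assume that the bundles are untwisted and $f$ is the identity. Let $a,b$ be their ranks, and put $h=c_1(\cO(1))$. Then $c_b(\cB(1))=\sum_i\pi^*c_i(\cB)\,h^{b-i}$, and $\pi_*h^{a-1+j}=c_j(-[\cA])$ by \cite[Sections 3.1 and 3.2]{Fu}. Since $b=a-1+n$, pushing forward gives $\sum_ic_i(\cB)\,c_{n-i}(-[\cA])$, as required.
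\end{proof}

Let $k=\C(\!(s)\!)(\!(t)\!)$. It is complete for the $t$-adic valuation, and its residue field $\C(\!(s)\!)$ is quasi-finite.

\begin{fact}[{\cite[Chapter XIII, \S\S2--3 and Chapter XIV, \S1]{Se}}]\label{fact:local}
For every finite extension $L/k$, the residue field of $L$ has trivial Brauer group. There are isomorphisms $\inv_L\colon\Br(L)\to\Q/\Z$ with $\inv_L(\kappa_L)=[L:k]\inv_k(\kappa)$ for $\kappa\in\Br(k)$. The cyclic algebra of degree $m$ attached to $k(s^{1/m})/k$ and $t$ has order $m$ in $\Br(k)$.
\end{fact}

\begin{lemma}\label{lem:vanish}
If $L/k$ is finite and $x\in M(L)$, then $x^*\alpha=0$.
\end{lemma}

\begin{proof}
Since $M$ is proper, $x$ extends to the valuation ring $\cO_L$. The Brauer group of a complete local ring is that of its residue field \cite[Proposition 6.9.1]{Po}, so $\Br(\cO_L)=0$.
\end{proof}

\begin{proposition}\label{prop:divisible}
Let $\cA\ne0$ and $\cB$ be $\alpha$-twisted vector bundles, and let $m\ge1$ satisfy $m(\rk\cB-\rk\cA)=n-1$. Then $m$ divides $e(\cA^{\oplus m},\cB^{\oplus m})$.
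\end{proposition}

\begin{proof}
Let $\kappa\in\Br(k)$ be the class of the cyclic algebra in Fact~\ref{fact:local}. As this algebra has degree $m$, there is a $\kappa$-twisted vector bundle $V$ of rank $m$ on $\Spec k$. The bundles $\cA_k\otimes V$ and $\cB_k\otimes V$ on $M_k$ are $(\alpha+\kappa)$-twisted. Put
\[Y:=\PP(\cA_k\otimes V),\qquad z:=c_{\mathrm{top}}\big((\cB_k\otimes V)(1)\big)\in\mathrm{CH}_0(Y).\]
Over $\bar k$, the gerbe of $\kappa$ is trivial and $V$ becomes $\bar k^{\oplus m}$. Thus $Y$ and its bundle become the base changes of $\PP(\cA^{\oplus m})$ and $\cB^{\oplus m}(1)$. Degrees are unchanged by field extension, so $\deg z=e(\cA^{\oplus m},\cB^{\oplus m})$.

Take a closed point of $Y$, with residue field $L$ and image $x\in M(L)$. The class $\alpha+\kappa$ vanishes on $Y$, so $x^*\alpha+\kappa_L=0$. Lemma~\ref{lem:vanish} gives $\kappa_L=0$, and then $m\mid[L:k]$ by Fact~\ref{fact:local}. Hence $m$ divides the degree of every zero-cycle on $Y$.
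\end{proof}

\section{Setup}

From now on, $(X,H)$ is as in Theorem~\ref{main}.

\subsection{Invariants and stability}

The group $N(X)$ is $K_0(X)$ modulo the kernel of the Euler form. It is free, with coordinates $(r,c_1,\chi)\in\Z\oplus\Num(X)\oplus\Z$. For a class of positive rank, put $\mu=\nu\cdot H$. Also put $\Delta_0:=\chi(\cO_X)/2$. For classes $a,b$ of positive rank and $\xi=\nu(b)-\nu(a)$, Riemann--Roch reads
\begin{equation}\label{eq:RR}
\chi(a,b)=r(a)r(b)\Big(2\Delta_0+\tfrac12\xi^2-\tfrac12\xi\cdot K_X-\Delta(a)-\Delta(b)\Big).
\end{equation}
In particular, $\chi(a,a)$ has the sign of $\Delta_0-\Delta(a)$. A sheaf $E$ is \emph{exceptional} if it is simple and $\Ext^i(E,E)=0$ for $i>0$. Slope-semistable sheaves are torsion-free by convention.

\begin{lemma}\label{lem:ext2}
If $E$ and $F$ are slope-semistable of the same slope, then $\Ext^2(E,F)=0$.
\end{lemma}

\begin{proof}
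This group is dual to $\Hom(F,E(K_X))$, and $\mu(E(K_X))<\mu(F)$.
\end{proof}

A \emph{$\mu$-subsheaf} of a slope-semistable sheaf $E$ is a saturated subsheaf $0\ne F\subsetneq E$ with $\mu(F)=\mu(E)$. Both $F$ and $E/F$ are then slope-semistable of that slope.

\begin{definition}\label{def:stability}
For $\beta\in\Num(X)_\Q$, define a function on classes of positive rank by $\gamma_\beta:=\chi/r+\beta\cdot\nu$. Let $\gamma$ be either some $\gamma_\beta$ or the zero function. A slope-semistable sheaf $E$ is \emph{$\gamma$-semistable} if $\gamma(F)\le\gamma(E)$ for all $\mu$-subsheaves $F$. It is \emph{$\gamma$-stable} if these inequalities are strict.
\end{definition}

The zero function gives slope (semi)stability. The function $\gamma_\beta$ gives the $\beta$-twisted (semi)stability of \cite{MW}, which we call \emph{$\beta$-\textup{(}semi\textup{)}stability}; for $\beta=0$ it is Gieseker's. Throughout, $\gamma$ denotes a function as in Definition~\ref{def:stability}. A direct sum of $\gamma$-semistable sheaves with the same values of $\mu$ and $\gamma$ is $\gamma$-semistable.

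\subsection{The spaces $M_\beta(w)$}

Let $w\in N(X)$ have positive rank. We use the following standard results from \cite{MW} and \cite[Chapters 1--4]{HL}. The twisted moduli spaces are also a case of \cite[Theorem 4.7]{Si}, applied to the algebra $\mathcal End(V)$ for a vector bundle $V$ of total slope $\beta$.

\begin{fact}\label{fact:moduli}\leavevmode
\begin{enumerate}
\item Both $\gamma$-stability and $\gamma$-semistability are open in flat families. Harder--Narasimhan and Jordan--H\"older filtrations exist for $\beta$-stability, and $\beta$-stable sheaves are simple.
\item The stack of $\beta$-semistable sheaves of class $w$ has the form $[R/\mathrm{GL}_N]$, where $R$ has a projective good quotient $M_\beta(w)$. The closed points of $M_\beta(w)$ correspond to polystable sheaves.
\item At a stable sheaf $E$ with $\Ext^2(E,E)=0$, the scheme $M_\beta(w)$ is smooth, and the Kodaira--Spencer map identifies its tangent space with $\Ext^1(E,E)$.
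\item Over the stable locus there is a universal sheaf twisted by the class of an Azumaya algebra \cite[Section 3.3]{Ca}.
\end{enumerate}
\end{fact}

\begin{notation}
Consider all slope-semistable sheaves $E$ of class $\lambda w$ with $0<\lambda\le1$. Let $\Sigma(w)$ be the set of classes $[F'/F]$, where $F\subsetneq F'$ and each of $F,F'$ is $0$, $E$ or a $\mu$-subsheaf of such an $E$. This set is finite. Indeed, only finitely many $\lambda$ occur, the sheaves $E$ are bounded \cite[Theorem 3.3.7]{HL}, and so are their torsion-free quotients of slope $\mu(w)$ \cite[Lemma 1.7.9]{HL}.

We call $\beta$ \emph{$w$-generic} if any two elements of $\Sigma(w)$ with the same value of $\gamma_\beta$ are proportional.
\end{notation}

\begin{lemma}\label{lem:refine}
Given $\gamma$ and $w$, there is a $w$-generic $\beta$ such that for all $a,b\in\Sigma(w)$:
\begin{enumerate}
\item if $\gamma(a)>\gamma(b)$, then $\gamma_\beta(a)>\gamma_\beta(b)$;
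\item if $\gamma(a)=\gamma(b)$ and $K_X\cdot\nu(a)<K_X\cdot\nu(b)$, then $\gamma_\beta(a)>\gamma_\beta(b)$.
\end{enumerate}
For sheaves of class $\lambda w$ with $0<\lambda\le1$, it follows that $\gamma$-stable implies $\beta$-stable, and that $\beta$-semistable implies $\gamma$-semistable.
\end{lemma}

\begin{proof}
If $\gamma=\gamma_{\beta_0}$, then (1) and (2) hold for $\beta=\beta_0-\varepsilon K_X$ with $\varepsilon>0$ small. If $\gamma$ is the zero function, they hold for $\beta=-cK_X$ with $c$ large. They are finitely many strict inequalities, so they hold on a nonempty open set of $\beta$.

Two classes with the same $\nu$ and the same $\gamma_\beta$ are proportional. Two classes with different $\nu$ have the same $\gamma_\beta$ only when $\beta$ lies on an affine hyperplane. Thus the open set contains a $w$-generic point. The last assertion is immediate from (1).
\end{proof}

\subsection{General sheaves}

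A \emph{complete family} is a flat family $(E_t)_{t\in T}$ of slope-semistable sheaves over a smooth irreducible variety, such that the morphism from $T$ to the stack of coherent sheaves is smooth. By Lemma~\ref{lem:ext2}, every slope-semistable sheaf belongs to a complete family. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:general}
Let $(E_t)_{t\in T}$ be a complete family of class $w$, and let $t_0\in T(\C)$.
\begin{enumerate}
\item For $t$ in a dense open subset of $T$, the following holds. If $E_t$ has a $\mu$-subsheaf of class $a$, then it has a $\mu$-subsheaf $F$ of class $a$ with $\Ext^1(F,E_t/F)=0$. In particular, $\chi(a,w-a)\ge0$.
\item If $F$ is a $\mu$-subsheaf of $E_{t_0}$ with $\Ext^1(F,E_{t_0}/F)=0$, then $E_t$ has a $\mu$-subsheaf of class $[F]$ for all $t$ near $t_0$.
\item For all $t$ near $t_0$, every $\mu$-subsheaf of $E_t$ has the class of a subsheaf of $E_{t_0}$.
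\end{enumerate}
\end{lemma}

\section{Compact components of stable sheaves}\label{sec:compact}

\begin{setup}\label{setup:M}
Let $\beta$ be arbitrary, and let $M$ be a connected component of $M_\beta(w)$ all of whose points are stable. By Lemma~\ref{lem:ext2} and Fact~\ref{fact:moduli}, it is smooth and projective of dimension $n=1-\chi(w,w)$. There is an $\alpha$-twisted universal sheaf $\cE$ on $M\times X$ for some $\alpha\in\Br(M)$. Let $p$ and $q$ be the projections to $M$ and $X$, and fix $f\colon M'\to M$ as in Notation~\ref{not:cover}.
\end{setup}

For a coherent sheaf $G$ on $X$, set
\[\Phi(G):=Rp_*R\mathcal Hom(q^*G,\cE).\]
This is an $\alpha$-twisted perfect complex of rank $\chi(G,w)$, and its formation commutes with base change on $M$. It induces a homomorphism $\Phi\colon K_0(X)\to K_0(M,\alpha)$. For $g\in K_0(X)$, define
\[I(g):=\frac{1}{\deg(f)}\deg c_n\big(-f^*\Phi(g)\big).\]

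\begin{lemma}\label{lem:numerical}
The number $I(g)$ depends only on the image of $g$ in $N(X)$.
\end{lemma}

\begin{proof}
Let $g$ be numerically trivial. Write $\cE'$ for the untwisted pullback of $\cE$ to $M'\times X$, and $p',q'$ for the projections. For $y\in K_0(M')$, the projection formula gives
\[\chi\big(M',y\cdot f^*\Phi(g)\big)=\chi\big(g,Rq'_*(p'^*y\otimes\cE')\big)=0.\]
The Chern character $K_0(M')_\Q\to\mathrm{CH}^*(M')_\Q$ is surjective and the Todd class is invertible. Hirzebruch--Riemann--Roch therefore shows that every $\ch_i(f^*\Phi(g))$ is numerically trivial. Numerically trivial cycles form an ideal, so the Chern classes of $-f^*\Phi(g)$ in positive degrees are numerically trivial too. The Whitney formula finishes the proof.
\end{proof}

\begin{lemma}\label{lem:count}
Let $G$ be a $\beta$-semistable sheaf of class $w$. Then $I([G])=1$ if $G$ belongs to $M$, and $I([G])=0$ otherwise.
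\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ext2}, the fibers $R\Hom(G,\cE_x)$ of $\Phi(G)$ have cohomology only in degrees $0$ and $1$. Truncating a locally free resolution, we represent $\Phi(G)$ by a complex $d\colon\cA\to\cB$ of twisted vector bundles in these degrees. After adding an acyclic complex, we may assume that $\cA\ne0$. We have $\rk\cB-\rk\cA=-\chi(w,w)=n-1$, so $I([G])=e(\cA,\cB)$ by Lemma~\ref{lem:e}.

The composite $\cO(-1)\to\pi^*\cA\to\pi^*\cB$ is a section of $\cB(1)$. Let $Z$ be its zero scheme. A closed point of $Z$ is a point $x\in M$ together with a line in $\ker d_x=\Hom(G,\cE_x)$. Since $G$ is semistable and $\cE_x$ is stable of the same class, any nonzero map $G\to\cE_x$ is an isomorphism. If $G$ does not belong to $M$, then $Z$ is empty and $e(\cA,\cB)=0$. Otherwise $G$ is simple and $Z$ has exactly one point.

It remains to check that this point is reduced. A $\C[\varepsilon]$-point of $Z$ consists of a tangent vector $\tau$ to $M$ and a line subbundle of $\tau^*\cA$ contained in
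\[\ker(\tau^*d)=\Hom_{X\times\Spec\C[\varepsilon]}(G\otimes\C[\varepsilon],\cE_\tau).\]
A generator of the subbundle is an isomorphism modulo $\varepsilon$, hence an isomorphism by flatness. So $\cE_\tau$ is the trivial deformation, and $\tau=0$. The kernel above is then $\C[\varepsilon]\cdot\mathrm{id}_G$, so the subbundle is constant. Thus $Z$ is a reduced point, and $e(\cA,\cB)=1$.
\end{proof}

\begin{theorem}\label{thm:primitive}
In Setup~\ref{setup:M}, the class $w$ is primitive in $N(X)$, and $M=M_\beta(w)$.
\end{theorem}

\begin{proof}
Applying Lemma~\ref{lem:count} to a member of $M$ and using Lemma~\ref{lem:numerical}, we get $I(g)=1$ for all $g\in K_0(X)$ of numerical class $w$. By Lemma~\ref{lem:count} again, every $\beta$-semistable sheaf of class $w$ belongs to $M$.

Now suppose that $w=mv$ with $v\in N(X)$ and $m\ge1$. Lift $v$ to $g\in K_0(X)$, and write $-\Phi(g)=[\cB]-[\cA]$ with twisted vector bundles $\cA\ne0$ and $\cB$. Then $m(\rk\cB-\rk\cA)=-\chi(w,w)=n-1$, and Lemma~\ref{lem:e} gives
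\[1=I(mg)=e(\cA^{\oplus m},\cB^{\oplus m}).\]
Proposition~\ref{prop:divisible} forces $m=1$.
\end{proof}

\begin{corollary}\label{cor:fine}
In Setup~\ref{setup:M}, there is an untwisted universal sheaf on $M\times X$.
\end{corollary}

\begin{proof}
Since $K_X\cdot H<0$, we have $H^2(X,\cO_X)=0$. So $\Num(X)$ is $H^2(X,\Z)$ modulo torsion, and it is unimodular. Let $D_1,\dots,D_\rho$ be divisors giving a basis. The classes $[\cO_X]$, $[\cO_X(D_i)]-[\cO_X]$ and $[\cO_x]$ form a basis of $N(X)$. In it, the Euler form is block anti-triangular, with anti-diagonal blocks $1$, $(-D_i\cdot D_j)$ and $1$. It is therefore unimodular.

As $w$ is primitive, some $g\in K_0(X)$ has $\chi(g,w)=1$. Then $\Phi(g)$ has rank one, so $\det\Phi(g)$ is an $\alpha$-twisted line bundle. Tensoring $\cE$ with its inverse gives the required sheaf.
\end{proof}

\section{Semistable sheaves}\label{sec:semistable}

\subsection{Generic twists}

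\begin{proposition}\label{prop:generic}
Let $w=du$ with $u$ primitive and $d\ge1$. Suppose that $\beta$ is $w$-generic and $M_\beta(w)\ne\emptyset$. Then $M_\beta(u)$ is nonempty and consists of stable sheaves. Moreover, the $\beta$-semistable sheaves of class $w$ are the members of a single complete family.
\end{proposition}

\begin{proof}
Let $1\le j\le d$. By genericity, the Jordan--H\"older factors of a $\beta$-semistable sheaf of class $ju$ have classes in $\Z_{>0}u$. In particular, $M_\beta(u)$ consists of stable sheaves.

We show by induction on $j$ that every connected component $C$ of $M_\beta(ju)$ contains a direct sum of $j$ members of $M_\beta(u)$. This is clear for $j=1$. For $j>1$, Theorem~\ref{thm:primitive} shows that $C$ contains a point that is not stable. It is represented by $E_1\oplus E_2$, where $E_i$ is $\beta$-semistable of class $j_iu$ and $0<j_i<j$. Let $C_i$ be the component of $M_\beta(j_iu)$ containing $E_i$. The direct sum morphism maps the connected scheme $C_1\times C_2$ into $C$, and the induction hypothesis applies to $C_1$ and $C_2$.

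Taking $j=d$ shows that $M_\beta(u)\ne\emptyset$. This space is connected by Theorem~\ref{thm:primitive}. Every component of $M_\beta(w)$ meets the image of $M_\beta(u)^d$, so $M_\beta(w)$ is connected as well.

Let $R\to M_\beta(w)$ be as in Fact~\ref{fact:moduli}. The connected components of $R$ are closed and invariant, so their images are closed and disjoint. Hence $R$ is connected. It is smooth by Lemma~\ref{lem:ext2}, so it carries the desired complete family.
\end{proof}

\subsection{Arbitrary twists and slope semistability}

A $\gamma$-semistable sheaf may become unstable when $\gamma$ is perturbed, so Proposition~\ref{prop:generic} does not apply directly. The perturbation in Lemma~\ref{lem:refine} points toward $-K_X$, and this forces an exceptional sheaf to appear at one end of the Harder--Narasimhan filtration. The same mechanism is used on del Pezzo surfaces in \cite{DLP,Ru,CH}.

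\begin{theorem}\label{thm:semistable}
Let $v\in N(X)$ have positive rank, and let $m\ge1$. There is a $\gamma$-semistable sheaf of class $mv$ if and only if there is one of class $v$.
\end{theorem}

\begin{proof}
Direct sums give one implication. We prove the other by induction on $r(v)$. Put $w=mv$ and choose $\beta$ as in Lemma~\ref{lem:refine}. Take a complete family of $\gamma$-semistable sheaves of class $w$, and let $E$ be a member satisfying Lemma~\ref{lem:general}(1). Let $G_1,\dots,G_\ell$ be the factors of its Harder--Narasimhan filtration for $\beta$, and let $v_i=[G_i]$. They all have slope $\mu(v)$, and
\[\gamma_\beta(v_1)>\dots>\gamma_\beta(v_\ell).\]

Suppose that $\ell=1$. By Proposition~\ref{prop:generic}, there is a $\beta$-stable sheaf whose class is the primitive class on the ray of $v$. It is $\gamma$-semistable by Lemma~\ref{lem:refine}, and a direct sum of copies of it has class $v$.

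Now suppose that $\ell\ge2$. The classes of the $G_i$ and of their $\mu$-subsheaves lie in $\Sigma(w)$. By Lemma~\ref{lem:refine}(1), each $G_i$ is $\gamma$-semistable and $\gamma(v_1)\ge\dots\ge\gamma(v_\ell)$. Also $\gamma(v_1)\le\gamma(w)$, and $\gamma(w)$ is the average of the $\gamma(v_i)$ weighted by rank. So $\gamma(v_i)=\gamma(w)$ for all $i$. Set $\xi=\nu(v_\ell)-\nu(v_1)$. Lemma~\ref{lem:refine}(2) gives $\xi\cdot K_X\ge0$. Since $\xi\cdot H=0$, the Hodge index theorem gives $\xi^2\le0$, with equality only if $\xi=0$.

For $i<j$, the groups $\Hom(G_i,G_j)$ and $\Ext^2(G_i,G_j)$ vanish, so $\chi(v_i,v_j)\le0$. On the other hand, Lemma~\ref{lem:general}(1) gives $\chi(v_1,w-v_1)\ge0$ and $\chi(w-v_\ell,v_\ell)\ge0$. Hence
\begin{equation}\label{eq:orth}
\chi(v_1,v_j)=0\quad(j>1),\qquad\chi(v_i,v_\ell)=0\quad(i<\ell).
\end{equation}
By \eqref{eq:RR}, the equality $\chi(v_1,v_\ell)=0$ says that
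\[\big(\Delta(v_1)-\Delta_0\big)+\big(\Delta(v_\ell)-\Delta_0\big)=\tfrac12\xi^2-\tfrac12\xi\cdot K_X.\]
If both terms on the left were nonnegative, we would get $\xi=0$ and $\Delta(v_1)=\Delta(v_\ell)=\Delta_0$. This contradicts $\gamma_\beta(v_1)>\gamma_\beta(v_\ell)$. So $\Delta(v_i)<\Delta_0$ for some $i\in\{1,\ell\}$, which we now fix.

Let $S$ be a Jordan--H\"older factor of $G_i$ for $\beta$. By genericity, $v_i=c[S]$ for some rational $c>0$. Thus $\chi(S,S)>0$. As $S$ is simple and $\Ext^2(S,S)=0$, we have $\chi(S,S)=1$. Now \eqref{eq:orth} gives
\[c=\chi(S,w)=m\,\chi(S,v)\quad\text{if }i=1,\qquad c=\chi(w,S)=m\,\chi(v,S)\quad\text{if }i=\ell.\]
In both cases $c/m$ is a positive integer. The class $v':=v-(c/m)[S]$ lies in $N(X)$ and has smaller positive rank than $v$. Moreover, $mv'$ is the class of the $\gamma$-semistable sheaf $\bigoplus_{j\ne i}G_j$. By induction there is a $\gamma$-semistable sheaf $E'$ of class $v'$.

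The sheaf $S$ is $\gamma$-semistable by Lemma~\ref{lem:refine}(1), and it has the same values of $\mu$ and $\gamma$ as $E'$. So $E'\oplus S^{\oplus c/m}$ is $\gamma$-semistable of class $v$.
\end{proof}

\begin{corollary}
The classes of $\gamma$-semistable sheaves with given values of $\mu$ and $\gamma$ are exactly the nonzero points of $N(X)$ in the convex cone that they generate.
\end{corollary}

\begin{proof}
Such a point is a nonnegative rational combination of generators. So a positive multiple of it is the class of a direct sum of these sheaves, and Theorem~\ref{thm:semistable} applies.
\end{proof}

\section{Stable sheaves}\label{sec:stable}

\subsection{Lowering the rank}

\begin{proposition}\label{prop:down}
Let $u$ be primitive and $d\ge2$. If there is a $\gamma$-stable sheaf of class $du$, then there is one of class $u$, and $\chi(u,u)<0$.
\end{proposition}

\begin{proof}
Choose $\beta$ as in Lemma~\ref{lem:refine} for $w=du$. The given sheaf is $\beta$-stable. By Proposition~\ref{prop:generic}, the $\beta$-semistable sheaves of class $du$ form one complete family. Its base is irreducible, so the $\gamma$-stable members form a dense open subset. Lemma~\ref{lem:general}(2) now shows:
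\begin{itemize}
\item[$(*)$] If $E$ is $\beta$-semistable of class $du$ and $F$ is a $\mu$-subsheaf with $\Ext^1(F,E/F)=0$, then $\gamma(F)<\gamma(E)$.
\end{itemize}

Proposition~\ref{prop:generic} also gives a $\beta$-stable sheaf $G$ of class $u$, which we may choose to satisfy Lemma~\ref{lem:general}(1). If $G$ were not $\gamma$-stable, it would have a $\mu$-subsheaf $F$ with $\gamma(F)\ge\gamma(G)$ and $\Ext^1(F,G/F)=0$. Then $F^{\oplus d}\subset G^{\oplus d}$ would violate $(*)$. So $G$ is $\gamma$-stable.

The given sheaf is simple, so $d^2\chi(u,u)\le1$, and hence $\chi(u,u)\le0$. If $\chi(u,u)=0$, then $M_\beta(u)$ is a curve, and it contains a sheaf $G'\not\cong G$. The groups $\Hom(G,G')$ and $\Ext^2(G,G')$ vanish, so $\Ext^1(G,G')=0$. Then $G\subset G\oplus G'^{\oplus(d-1)}$ violates $(*)$.
\end{proof}

\subsection{Raising the rank and the discriminant}

\begin{lemma}\label{lem:up}
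If $G$ is $\beta$-stable with $\chi(G,G)<0$, then there is a $\beta$-stable sheaf of class $j[G]$ for every $j\ge1$.
\end{lemma}

\begin{proof}
Put $G^{\oplus j}$ in a complete family, and let $E$ be a member satisfying parts (1) and (3) of Lemma~\ref{lem:general}. Suppose that $E$ has a $\mu$-subsheaf of class $a$ with $\gamma_\beta(a)\ge\gamma_\beta(G)$. Then $a$ is the class of a subsheaf $F_0\subset G^{\oplus j}$.

Intersecting with the partial sums $G^{\oplus i}$ filters $F_0$, with graded pieces contained in $G$. For a nonzero subsheaf of $G$, the pair $(\mu,\gamma_\beta)$ is lexicographically at most that of $G$, with equality only for $G$ itself. So each nonzero piece is $G$, and $a=i[G]$ with $0<i<j$. But then $\chi(a,j[G]-a)<0$, contrary to Lemma~\ref{lem:general}(1).
\end{proof}

\begin{proposition}\label{prop:up}
Let $G$ be slope-stable with $\Delta(G)\ge\Delta_0$. Let $j\ge1$ and $c\ge0$ be integers, put $w=j[G]-c[\cO_x]$, and assume that $\Delta(w)>\Delta_0$. Then there is a slope-stable sheaf of class $w$.
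\end{proposition}

\begin{proof}
Choose a subsheaf $E_0\subset G^{\oplus j}$ of colength $c$. It is slope-semistable. Put it in a complete family, and let $E$ be a member satisfying parts (1) and (3) of Lemma~\ref{lem:general}.

Every $\mu$-subsheaf $F$ of $E$ has the class of a subsheaf $F_0\subset G^{\oplus j}$. Filter $F_0$ as in Lemma~\ref{lem:up}. Each nonzero graded piece has slope $\mu(G)$, so it has finite colength in $G$ by slope stability. Therefore
\begin{equation}\label{eq:sub}
\nu(F)=\nu(G)\quad\text{and}\quad\Delta(F)\ge\Delta(G).
\end{equation}

Suppose that such an $F$ exists, and let $Q=E/F$. Then $\nu(Q)=\nu(G)$, so Lemma~\ref{lem:general}(1) and \eqref{eq:RR} give $\Delta(F)+\Delta(Q)\le2\Delta_0$. Hence $\Delta(Q)\le\Delta_0<\Delta(w)$. Since $\Delta(w)$ is a weighted average of $\Delta(F)$ and $\Delta(Q)$, we get $\Delta(F)>\Delta(w)\ge\Delta(G)$. Thus $\Delta(G)+\Delta(Q)<2\Delta_0$.

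Let $Q_1\subset Q$ be the first step of the Gieseker Harder--Narasimhan filtration. Its preimage in $E$ is either $E$ or a $\mu$-subsheaf, so $\nu(Q_1)=\nu(G)$ by \eqref{eq:sub}. It follows that $\Delta(Q_1)\le\Delta(Q)$, and so
\[\Delta(G)+\Delta(Q_1)<2\Delta_0.\]
By \eqref{eq:RR} and Lemma~\ref{lem:ext2}, this gives $\Hom(Q_1,G)\ne0$. It also gives $\Delta(Q_1)<\Delta_0\le\Delta(G)$, so $Q_1$ has larger reduced Hilbert polynomial than $G$. These conclusions are incompatible, because both sheaves are Gieseker semistable. Hence $E$ is slope-stable.
\end{proof}

\begin{theorem}\label{thm:stable}
Let $v\in N(X)$ have positive rank, and let $m\ge2$. There is a $\gamma$-stable sheaf of class $mv$ if and only if there is one of class $v$ and $\chi(v,v)<0$.
\end{theorem}

\begin{proof}
The ``if'' direction is Lemma~\ref{lem:up} when $\gamma=\gamma_\beta$. It is Proposition~\ref{prop:up} with $c=0$ when $\gamma$ is the zero function. Conversely, write $v=ju$ with $u$ primitive and $j\ge1$. Proposition~\ref{prop:down} gives a $\gamma$-stable sheaf of class $u$ and shows that $\chi(u,u)<0$. The direction already proved then gives one of class $ju$.
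\end{proof}

\subsection{The sharp Bogomolov inequality}

For $\nu\in\Num(X)_\Q$, define
\[\delta_H(\nu):=\inf\{\Delta(G):G\text{ slope-stable},\ \nu(G)=\nu,\ \Delta(G)\ge\Delta_0\}.\]
The set is nonempty, because slope-stable bundles of any given rank $r\ge2$ and determinant exist with arbitrarily large $c_2$; see \cite[Section 5.2]{HL}.

\begin{corollary}\label{cor:delta}
Let $v\in N(X)$ have positive rank and total slope $\nu$. If $\Delta(v)>\delta_H(\nu)$, then there is a slope-stable sheaf of class $v$. If $\Delta(v)<\delta_H(\nu)$, then every slope-stable sheaf of class $v$ is exceptional.
\end{corollary}

\begin{proof}
In the first case, choose a slope-stable $G$ of total slope $\nu$ with $\Delta_0\le\Delta(G)<\Delta(v)$. The classes $r(G)v$ and $r(v)[G]$ have the same rank and first Chern class. Comparing discriminants, we find
\[r(G)\,v=r(v)[G]-c[\cO_x]\]
for an integer $c>0$. Proposition~\ref{prop:up} gives a slope-stable sheaf of class $r(G)v$, and Theorem~\ref{thm:stable} gives one of class $v$.

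In the second case, let $E$ be slope-stable of class $v$. The definition of $\delta_H$ forces $\Delta(E)<\Delta_0$, so $\chi(E,E)>0$. Since $E$ is simple and $\Ext^2(E,E)=0$, we conclude that $\Ext^1(E,E)=0$.
\end{proof}

\section*{Appendix. Subsheaves of a general sheaf}

The argument below is the standard one of \cite[Section 1]{DLP}. Its counterpart for quiver representations is due to Schofield \cite{Sc}.

\begin{proof}[Proof of Lemma~\ref{lem:general}]
For $a\in\Sigma(w)$ with $r(a)<r(w)$, let $\overline W_a\to T$ be the relative Quot scheme of quotients of $E_t$ whose kernel has class $a$. It is projective over $T$. Let $W_a$ be the open subscheme where the quotient is torsion-free. Its closed points are the $\mu$-subsheaves of class $a$.

We use the following deformation theory \cite[Sections 2.2 and 2.A]{HL}. At a point $y=(t,F\subset E)$ of $W_a$, where $E=E_t$, there is an exact sequence
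\[0\to\Hom(F,E/F)\to T_yW_a\to T_tT\xrightarrow{\ \omega\ }\Ext^1(F,E/F).\]
If the last group vanishes, then $W_a\to T$ is smooth at $y$. The map $\omega$ is, up to sign, the composite
\[T_tT\to\Ext^1(E,E)\to\Ext^1(F,E)\to\Ext^1(F,E/F).\]
The first arrow is surjective because the family is complete. The other two are surjective because $\Ext^2(E/F,E)=\Ext^2(F,F)=0$ by Lemma~\ref{lem:ext2}. So $\omega$ is surjective.

For (1), remove from $T$ the closures of the images of those $W_a$ that do not dominate it. If $W_a$ dominates $T$, apply generic smoothness to a dominating irreducible component with its reduced structure. Over each $t$ in a dense open subset, we obtain a point $y$ at which $T_yW_a\to T_tT$ is surjective. There $\omega=0$, so $\Ext^1(F,E/F)=0$ and $\chi(a,w-a)=\dim\Hom(F,E/F)\ge0$. As $\Sigma(w)$ is finite, this proves (1).

Part (2) holds because smooth morphisms are open. For (3), remove the images of those $\overline W_a$ whose fiber over $t_0$ is empty. These are finitely many closed subsets not containing $t_0$.
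\end{proof}

\end{document}
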